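# Shortest k disjoint paths in planar and surface graphs in polynomial time

Claude

*Autonomous unpublished manuscript*

**Abstract.** Given an undirected graph with nonnegative edge weights and $k$ terminal pairs, we seek vertex-disjoint paths of minimum total weight joining the pairs. Whether this can be done in polynomial time in planar graphs has been open even for $k=3$. We give a deterministic polynomial-time algorithm for every fixed $k$, with terminals in arbitrary position. On a surface of Euler genus $g$, the exponent is $O(k+g)$.

## 1. Introduction

In the *min-sum disjoint paths problem* we are given an undirected graph, nonnegative integer edge weights $w$, and distinct terminals $s_1,t_1,\dots,s_k,t_k$. We must find vertex-disjoint $s_i$–$t_i$ paths of minimum total weight, or report that no such disjoint paths exist.

**Previous results.** Björklund and Husfeldt [3] gave a randomized polynomial-time algorithm for $k=2$ in general graphs with polynomially bounded weights. In planar graphs, polynomial-time algorithms were known for special positions of the terminals:

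- all sources on one face and all sinks on another (Colin de Verdière and Schrijver [8]);
- two pairs on two faces, or three pairs on one face (Kobayashi and Sommer [13]);
- pairs appearing consecutively on one face (Borradaile, Nayyeri and Zafarani [4]);
- for fixed $k$, by algebraic methods: all terminals on one face (Datta, Iyer, Kulkarni and Mukherjee [10]), all but one on one face (Kobayashi and Terao [14]), or an odd number on each of two faces (Chakraborty and Datta [6]).

Mari, Mukherjee, Pilipczuk and Sankowski [17] showed that the problem is fixed-parameter tractable on grids. Pilipczuk, Stamoulis and Włodarczyk [19] record that "the polynomial-time solvability of the case $k=3$ remains open, even in the setting of planar graphs"; see also [2].

The recent algorithms for *disjoint shortest paths* [1, 5, 16, 19] require each path to be individually shortest. They decide only whether the min-sum optimum equals the sum of the terminal distances.

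**New result.** We settle the planar problem for every fixed $k$.

**Theorem 1.** *Let an $n$-vertex undirected graph be given with an embedding in a surface of Euler genus $g$, orientable or not, and with nonnegative integer edge weights of at most $L$ bits. The min-sum disjoint paths problem for any $k$ terminal pairs can be solved deterministically in time $n^{O(k+g)}L^{O(1)}$.*

To my knowledge, this is new even for $k=2$ and $g=0$, because the algorithm is deterministic and allows weights written in binary. Section 7 extends it to disjoint Steiner trees and minimum-weight subdivisions.

**Method and credit.** The starting point is the surface-cutting approach of Cho, Oh and Wiederrecht [7], which builds on Schrijver's cohomological method [20]. One cuts the surface along $O(k+g)$ curves, describes the class of a solution by a weighted chord diagram in a disc, and treats each class separately. Section 3 proves the version we need, which requires no treewidth bound on the curves.

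Those papers decide feasibility within a class. We optimize within a class, in three steps.

1. We represent solutions by maps to a tree and solve a half-integral relaxation. Some integral optimum is a rounding of the relaxed optimum. This uses the ideas of discrete convexity on trees due to Kolmogorov [15] and Hirai [12].
2. Finding the best rounding reduces to weighted 2-SAT on a graph drawn on the surface. We prove that this graph has only $O(k+g)$ unbalanced disc faces. This is the main structural step.
3. We solve such instances by adapting the slack-space method of Conforti, Fiorini, Huynh, Joret and Weltge [9] for stable sets.

The proofs rely only on linear programming, elementary surface topology, and convexity of the distance in a tree.

## 2. Solutions as placements in a tree

We may assume that $k\ge2$, that the input graph is simple and connected, and that its embedding is cellular. For each $i$, add an edge $e_i=s_it_i$ of weight zero, using a new handle if necessary. The resulting multigraph $G$ is cellularly embedded in a closed surface $\Sigma$ of Euler genus $\gamma\le g+2k$.

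A *solution* is now a family of vertex-disjoint cycles $C_1,\dots,C_k$ with $e_i\in C_i$. Cycles of length two are allowed.

**The triangulation $K$.** The *nodes* of $K$ are the vertices and faces of $G$. Each corner of a face $F$ at a vertex $v$ gives a *radial edge* $vF$. Each edge $e$ of $G$ gives a *dual edge* $e^*$ joining the faces on its two sides.

These edges divide $\Sigma$ into triangles, each with two radial sides and one dual side. Loops, parallel edges and identifications on the boundary of a triangle are allowed. Let $Z$ be the set of ends of $e_1^*,\dots,e_k^*$, so $|Z|\le2k$.

**The tree $T$.** Let
$$\Lambda=\langle a_1,\dots,a_k\mid a_1^2=\dots=a_k^2=1\rangle .$$
Its elements are stored as reduced words. Let $T$ be its Cayley tree with every edge subdivided once, and let $d$ be the distance in $T$.

The *white* vertices of $T$ are the elements of $\Lambda$. The *black* vertices of *type* $i$ are the pairs $\{h,ha_i\}$, each adjacent to its two elements. A white vertex has one neighbour of each type. Left multiplication by $\Lambda$ preserves distances, colours and types.

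**Connections and placements.** A *connection* $\varphi$ assigns an element of $\Lambda$ to each oriented edge of $K$ so that:

- reversing an edge inverts its value;
- the product around each triangle is $1$;
- $\varphi(e_i^*)=a_i$ for every $i$.

The product $\varphi(P)$ along a walk $P$ depends only on the homotopy class of $P$ with its ends fixed.

A *placement* $x$ assigns a vertex $x_u$ of $T$ to every node $u$, with $x_u=1$ for $u\in Z$. Given $\varphi$, an edge $\varepsilon$ from $u$ to $v$ has *length*
$$\ell_x(\varepsilon)=d\bigl(x_u,\varphi(\varepsilon)x_v\bigr).$$
If this is positive, the *direction* of $\varepsilon$ at $u$ is the neighbour of $x_u$ on the path to $\varphi(\varepsilon)x_v$.

A face node is *proper* if it is placed at a white vertex. A vertex node is *proper* if it is placed at a black vertex. Since $T$ is bipartite, we have:

**(P)** If the ends of an edge are both proper or both improper, its length is odd when the edge is radial and even when it is dual. Otherwise these parities are reversed.

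A placement is *integral* if all nodes are proper. It is *feasible* if all radial edges have length at most one.

Put $M=1+2\sum_e w(e)$ and define
$$f(x)=\sum_{\varepsilon\in E(K)}f_\varepsilon(\ell_x(\varepsilon)),\qquad 
f_\varepsilon(t)=\begin{cases}w(e)\,t&\text{if }\varepsilon=e^*,\\ M\max(t-1,0)&\text{if }\varepsilon\text{ is radial.}\end{cases}$$
Each $f_\varepsilon$ is convex and nondecreasing. In a feasible placement, dual edges have length at most two, by the triangle inequality. Hence $x$ is feasible if and only if $f(x)<M$.

**Lemma 2.**

*(a) A feasible integral placement $y$, for any connection, yields in polynomial time a solution of weight at most $f(y)/2$.*

*(b) For every solution there is a connection $\psi$ with $\psi(e^*)=a_i$ for $e\in C_i$ and $\psi(e^*)=1$ for unused edges $e$. It admits a feasible integral placement $y$ with $f(y)$ equal to twice the weight of the solution.*

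*Proof.* (a) If $e^*$ goes from $F$ to $F'$, label $e$ by $y_F^{-1}\varphi(e^*)y_{F'}$. Then $e_i$ has label $a_i$.

Let $v$ be a vertex with $y_v$ of type $i$. For each radial edge $c$ from $v$ to a face $F$, the element $h_c=\varphi(c)y_F$ belongs to the pair $y_v$. If $c,c'$ flank the edge $e$ at $v$, the triangle relation shows that $h_c^{-1}h_{c'}$ is the label of $e$ or its inverse. Thus every edge at $v$ has label $1$ or $a_i$, and an even number have label $a_i$.

For each $i$, the edges labelled $a_i$ therefore form a subgraph with even degrees containing $e_i$. These subgraphs are vertex-disjoint and have total weight $f(y)/2$. Choose a cycle through $e_i$ in each.

(b) Around each vertex $v$, the prescribed values on dual edges have product $1$. Give one radial edge at $v$ the value $1$, and determine the others by the triangle relations.

Put $y_F=1$ for all faces. Put $y_v=\{1,a_i\}$ if $v\in C_i$, choosing $i$ arbitrarily if $v$ is unused. Every radial length is one. The length of $e^*$ is two if $e$ is used and zero otherwise. ∎

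Connections $\varphi,\psi$ are *equivalent* if there are elements $h_u\in\Lambda$, equal to $1$ on $Z$, such that $\psi(\varepsilon)=h_u^{-1}\varphi(\varepsilon)h_v$ for every edge $\varepsilon$ from $u$ to $v$. Replacing each $x_u$ by $h_u^{-1}x_u$ is then a bijection from placements for $\varphi$ to placements for $\psi$. It preserves all lengths and colours.

## 3. Cutting the surface

**Lemma 3.** *In time $n^{O(k+\gamma)}$ one can list connections whose values have at most $4n$ letters, such that every connection $\psi$ from Lemma 2(b) is equivalent to a listed one.*

*Proof.* Take a spanning tree of $G$. The duals of the remaining edges form a connected graph of cycle rank $\gamma$ whose complement in $\Sigma$ is an open disc. Repeatedly delete leaves outside $Z$, and call the result $X$. Its complement is still an open disc. It has an edge, because on the sphere the non-bridge $e_1$ has two distinct incident faces.

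The nodes in $Z$ and the nodes of degree at least three divide $X$ into $b=O(k+\gamma)$ *segments*. Cutting along $X$ gives a polygon with $2b$ sides.

The cycles of a solution cross $X$ at most $n$ times. Label each crossing of $C_i$ by $a_i$. The product of the labels along a segment is its $\psi$-value.

Discard curves that miss $X$. The others form disjoint chords in the polygon. If a chord has both ends on one side, take an innermost such chord and push it across that side. This isotopy removes two consecutive crossings with the same label, so it preserves all segment products. Repeat both operations until every chord joins distinct sides. At most $k$ closed curves remain.

The resulting chord diagram is determined by the number of chords between each pair of sides. The pairs that occur form a simple outerplanar graph on $2b$ vertices, so there are at most $4b$ of them. Since $b=n^{O(1)}$, there are $n^{O(b)}$ diagrams with at most $n$ chords. Enumerate them, keep those that glue to at most $k$ closed curves, and try all labellings of these curves by generators. One choice gives the segment products of $\psi$.

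For each choice, put each segment's product on its first edge and put $1$ on its other edges. Discard the choice unless the product around the polygon is $1$. Give each boundary node of the polygon a potential $p_u$ equal to the product along the boundary from a fixed corner. Give interior nodes potential $1$. The formula $\varphi(uv)=p_u^{-1}p_v$ extends the assignment to $K$, satisfies the triangle relations, and uses at most $4n$ letters per edge. List $\varphi$ if $\varphi(e_i^*)=a_i$ for all $i$.

Suppose $\varphi$ has the same segment products as $\psi$. Fix $u_0\in Z$. Every closed walk at $u_0$ is homotopic to a concatenation of segments, so $\varphi$ and $\psi$ agree on all such walks. Hence $h_u=\varphi(P)^{-1}\psi(P)$ is independent of the walk $P$ from $u_0$ to $u$. It equals $1$ on $Z$, and $\psi(uv)=h_u^{-1}\varphi(uv)h_v$. In particular $\varphi(e_i^*)=a_i$, so $\varphi$ is listed and is equivalent to $\psi$. ∎

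## 4. The relaxation

Fix a listed connection. In this section we minimize $f$ over all placements, integral or not.

For placements $x,y$, let $m_u$ be the midpoint of the path from $x_u$ to $y_u$. If $m_u$ is a vertex, put $(x\vee y)_u=(x\wedge y)_u=m_u$. Otherwise $m_u$ is the middle of an edge of $T$. Let $(x\vee y)_u$ be the end that is proper for $u$, and let $(x\wedge y)_u$ be the other end.

**Lemma 4.** $f(x\vee y)+f(x\wedge y)\le f(x)+f(y)$.

*Proof.* We prove the inequality for the term of each edge $\varepsilon$, from $u$ to $v$. Put $m=m_u$, $m'=\varphi(\varepsilon)m_v$ and $D=d(m,m')$. Convexity of the distance in a tree gives
$$2D\le\ell_x(\varepsilon)+\ell_y(\varepsilon).$$

If $m,m'$ are the middle of the same edge, both new lengths are zero when $\varepsilon$ is dual, and both are one when it is radial. Both new terms vanish.

Otherwise the two new lengths are:

- $D,D$ if $m,m'$ are both vertices;
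- $D-\frac12,D+\frac12$ if exactly one is a vertex;
- $D,D$ or $D-1,D+1$ if neither is a vertex.

In the last case, if $\varepsilon$ is radial, both lengths are odd by (P), and so at least one. Thus in every case $f_\varepsilon$ is affine between the two new lengths. The new terms sum to $2f_\varepsilon(D)$. By monotonicity and convexity, this is at most $f_\varepsilon(\ell_x(\varepsilon))+f_\varepsilon(\ell_y(\varepsilon))$. ∎

A *rounding* of $x$ keeps each proper node fixed and moves each improper node to a neighbouring vertex of $T$. Every rounding is integral.

**Lemma 5.** *If $x$ minimizes $f$ and $y$ is integral, then some rounding $y'$ of $x$ has $f(y')\le f(y)$.*

*Proof.* Repeatedly replace $y$ by $x\vee y$. Since $f(x\wedge y)\ge f(x)$, Lemma 4 shows that $f(y)$ never increases.

A distance $d(x_u,y_u)\ge2$ strictly decreases but stays positive. A distance of one becomes zero if $u$ is proper in $x$, and stays one otherwise. A distance of zero stays zero. For $u$ improper in $x$, the initial distance is positive. The process therefore ends at a rounding of $x$. ∎

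**Lemma 6.** *A minimizer of $f$ can be found in time $(nL)^{O(1)}$.*

*Proof.* Given $x$, let $S$ be either the set of improper nodes or the set of proper nodes outside $Z$. An *$S$-move* moves some nodes of $S$ to neighbouring vertices and fixes all other nodes. Start with $x^0\equiv1$, and repeatedly make the best move of either kind while it improves $f$.

*Number of moves.* We have $f(x^0)\le Mn^{O(1)}$. Any placement with no larger value has radial lengths $n^{O(1)}$. The radial edges connect all nodes to $Z$, and the values of $\varphi$ have at most $4n$ letters. All values of such a placement therefore lie within distance $n^{O(1)}$ of $1$. Thus the words we store are short, and any two such placements are coordinatewise within distance $\Delta$, for some power of two $\Delta=n^{O(1)}$.

Let $y$ be a minimizer and put $\delta=f(x)-f(y)$. Replacing $y$ by the better of $x\vee y$ and $x\wedge y$ halves the distance bound. By Lemma 4 it keeps at least half of the improvement over $x$. After $\log_2\Delta$ replacements, $y$ is coordinatewise within distance one of $x$.

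At that point $x\vee y$ and $x\wedge y$ are moves of the two allowed kinds. One of them improves $f(x)$ by at least $\delta/(2\Delta)$. Since $f$ is integer-valued, $O(\Delta\log(nM))$ moves reach a minimizer.

*Finding the best $S$-move.* Introduce a variable $\xi_u(\alpha)\in[-1,1]$ for every neighbour $\alpha$ of $x_u$. Require
$$\xi_u(\alpha)+\xi_u(\beta)\le0\quad(\alpha\ne\beta),\qquad \xi_u=0\quad(u\notin S).$$
Encode staying by the zero vector. Encode moving to $\alpha$ by the vector $\chi_\alpha$ that equals $1$ at $\alpha$ and $-1$ elsewhere.

For an edge $\varepsilon=uv$ of length $\ell>0$, with directions $\alpha$ at $u$ and $\beta$ at $v$, put
$$J_\varepsilon(\xi)=\ell-\xi_u(\alpha)-\xi_v(\beta).$$
If $\ell=0$, identify the neighbours of $x_u$ and $x_v$ through $\varphi(\varepsilon)$, and put $J_\varepsilon(\xi)=\|\xi_u-\xi_v\|_\infty$.

For an encoded move, $J_\varepsilon$ is the new length, except when $\ell=1$ and the ends exchange positions. In that case both ends lie in $S$, so the edge is radial by (P), and its term is zero under either calculation. Minimizing $\sum_\varepsilon f_\varepsilon(J_\varepsilon(\xi))$ is therefore a linear programming relaxation of the best-move problem. We round an optimum $\xi$ without loss.

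Let $p\ge p'$ be the two largest entries of $\xi_u$, with $p$ attained at $\alpha_u$. Put $t_u=(p-p')/2$ and replace $\xi_u$ by $t_u\chi_{\alpha_u}$. No entry decreases, because $p+p'\le0$. So $J_\varepsilon$ does not increase when $\ell>0$.

Now let $\ell=0$. If $\alpha_u=\alpha_v$, the new norm is $|t_u-t_v|$. This is at most the old norm, since order statistics are 1-Lipschitz. Otherwise the new norm is
$$t_u+t_v\le\tfrac12\bigl(\xi_u(\alpha_u)-\xi_u(\alpha_v)+\xi_v(\alpha_v)-\xi_v(\alpha_u)\bigr),$$
where the right side uses the old vectors. This too is at most the old norm. We may thus assume $\xi_u=t_u\chi_{\alpha_u}$ for all $u$.

Choose $\theta$ uniformly in $(0,1)$, and move $u$ to $\alpha_u$ exactly when $t_u>\theta$. Let $\xi^\theta$ encode this move. Directly from the formulas, $\mathbb E\,J_\varepsilon(\xi^\theta)=J_\varepsilon(\xi)$ for every edge. Hence the dual terms are preserved in expectation.

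The radial terms are also preserved, because $J_\varepsilon(\xi^\theta)-1$ never takes both a positive and a negative value as $\theta$ varies:

- For $\ell\ge3$ it is nonnegative.
- For $\ell=0$ or $\ell=2$, at most one end lies in $S$ by (P). It is then nonpositive or nonnegative, respectively.
- For $\ell=1$ it equals $-\xi^\theta_u(\alpha)-\xi^\theta_v(\beta)$. Thresholding applies an odd nondecreasing function to each entry, so it weakly preserves the sign of a sum of two entries.

Thus one of the at most $|S|+1$ distinct threshold moves attains the linear programming optimum. ∎

## 5. The structure of the rounding problem

Suppose that the minimizer $x$ is feasible.

### Level curves

Lift $K$ to the universal cover $\widetilde\Sigma$ and fix a base node. Give a lift of $u$ the *value* $\varphi(P)x_u$, where $P$ is the projection of a walk from the base node to that lift. The length of an edge is then the distance between the values of the ends of any of its lifts.

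The values are equivariant: a deck transformation acts on them by a left multiplication determined by $\varphi$. Conversely, every equivariant assignment of values arises from an assignment to the nodes of $K$.

Mark $\ell_x(\varepsilon)$ points on each edge $\varepsilon$. Consider a triangle with vertex corner $v$ and face corners $F,F'$. Feasibility leaves five possibilities, and we join the marked points as follows.

| Lengths of $vF,\ vF',\ FF'$ | Arcs drawn |
|---|---|
| $0,0,0$ | none |
| $1,0,1$ | one cutting off $F$ |
| $0,1,1$ | one cutting off $F'$ |
| $1,1,0$ | one cutting off $v$ |
| $1,1,2$ | one cutting off $F$ and one cutting off $F'$ |

The arcs form disjoint simple closed curves in $\Sigma$, called *level curves*. The components of their complement are *regions*.

In a lifted triangle, the pieces correspond to the distinct values at its corners. These values agree across sides. In particular, the middle part of a side of length two receives the midpoint of its end values from both triangles. So each region in $\widetilde\Sigma$ has a single value, and crossing a level curve changes the value to a neighbour in $T$.

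Consequently, every region in $\Sigma$ is white or black, and every black region has a type. Each level curve has a white region on one side and a black region on the other. Give the curve the type of its black region.

Call $x$ *clean* if every region that is a disc contains a node of $Z$. We can make $x$ clean in polynomial time. If a disc region avoids $Z$, give the nodes in each of its lifts the value of the region just outside that lift. This change is equivariant and fixes $Z$. Each new edge length is at most the number of its marked points not on the boundary of the disc. So $x$ remains a feasible minimizer, and the sum of all lengths decreases. That sum is initially at most $2|E(K)|$.

From now on assume that $x$ is clean, and put
$$q=2\gamma+4k.$$
A *tripod* is an embedded copy of $K_{1,3}$ whose leaves lie on level curves of three different types, and whose other points lie in one region.

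**Lemma 7.** *Any family of pairwise disjoint tripods has at most $q$ members.*

*Proof.* Let $N$ be the closure of a region with $b$ boundary curves that contains $t\ge1$ of the tripods. Cap each boundary curve by a disc, put a vertex in each cap, and extend the tripods to these vertices.

This embeds a simple bipartite graph with $t+b$ vertices and $3t$ edges in a closed surface of Euler characteristic $\chi(N)+b$. Euler's inequality gives
$$3t\le2\bigl(t+b-\chi(N)-b\bigr),$$
so $t\le-2\chi(N)$.

The Euler characteristics of the regions sum to $2-\gamma$. Only discs contribute positively, and there are at most $|Z|\le2k$ of them. The total number of tripods is therefore at most $2(\gamma-2+2k)\le q$. ∎

### Reduction to Boolean variables

Consider a rounding of $x$. Say that an end of an edge of positive length moves *inward* if it moves in the direction of that edge, and *outward* if it moves to another neighbour.

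By (P), a radial edge with at most one improper end has length one after any rounding. A radial edge with two improper ends has length one in $x$. Its new length is three if both ends move outward, and one otherwise. Feasibility is therefore equivalent to:

**(R)** On every radial edge with two improper ends, at least one end moves inward.

Call an improper vertex node *branching* if its radial edges of length one have at least three different directions at it. Distinct neighbours of a white vertex have distinct types. The initial parts of three such edges, up to their marked points, therefore form a tripod. These tripods are disjoint for different nodes, so there are at most $q$ branching nodes.

We try all of the at most $k^q$ ways of moving the branching nodes. Once their moves are fixed, (R) prescribes the moves of some face nodes. Discard a choice if its prescriptions conflict.

Give every other improper node $u$ two *options*:

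- For a face node, take the two neighbours of $x_u$.
- For a vertex node, take two neighbours of $x_u$ that include all directions of its radial edges of length one.

This restriction loses nothing. An excluded move is inward for no edge, and the cost of a feasible rounding depends only on the face nodes. Encode the two options by $z_u\in\{-1,1\}$.

Condition (R) on an edge $\varepsilon=uv$ between two of these nodes has the form
$$\sigma_{\varepsilon,u}z_u+\sigma_{\varepsilon,v}z_v\ge0,\qquad \sigma_{\varepsilon,u},\sigma_{\varepsilon,v}\in\{-1,1\}. \tag{1}$$
Equality means that exactly one end moves inward.

Next consider the new length of a dual edge from $F$ to $F'$.

- If at most one end is improper, the new length is an affine function of at most one variable.
- If both ends are improper and the old length is two, the new length is twice the number of ends moving outward. This is also affine.
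- If both ends are improper and the old length is zero, the connection identifies their options. The new length is $|z_F-\eta z_{F'}|$ for a fixed sign $\eta$.

In the last case, subdivide the dual edge by an auxiliary node $a$ with a variable $z_a\in\{-1,1\}$. Impose $z_a-z_F\ge0$ and $z_a-\eta z_{F'}\ge0$ on its two halves. Replace the length by $2z_a-z_F-\eta z_{F'}$, whose minimum over $z_a$ is the true length.

These new constraints also have form (1). In the universal cover, give $a$ the same two options as $F$, encoded in the same way. Equality on either half then means that its ends choose the same vertex of $T$.

Let $H$ be the graph whose vertices carry the variables and whose edges carry the constraints. It is a loopless multigraph embedded in $\Sigma$. For each choice at the branching nodes, we must minimize a linear function subject to (1) and the prescribed values.

Call a closed walk in $H$ *balanced* if signs can be assigned to its cyclic sequence of vertex occurrences so that (1) holds with equality at each step. Different occurrences of a vertex may receive different signs. A face that is an open disc is *balanced* if its boundary walk is.

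**Lemma 8.** *Every connected subgraph of $H$ has at most $q$ unbalanced disc faces in $\Sigma$.*

*Proof.* By Lemma 7, it suffices to show that a disc face containing no tripod is balanced.

Parametrize the face by a closed disc whose boundary traverses the facial walk $W$, and lift this map to $\widetilde\Sigma$. The level curves pull back to disjoint chords and closed curves. There is one chord end on each traversal of a radial edge in $W$, and none on the other edges of $W$.

These curves divide the disc into pieces whose adjacency graph is a tree. Each piece has a value in $T$. If the neighbours of some piece had three distinct values, that piece would be white and would be bounded by curves of three different types. The open face would then contain a tripod. So the neighbours of each piece have at most two values.

Propagating along the adjacency tree, we can therefore give each curve a transverse orientation with the following property:

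> Two curves bounding a piece both point into it, or both point out of it, exactly when the pieces beyond them have the same value.

Consider a traversal of a radial edge in $W$, and name its ends $u,v$ so that its chord points from $u$ to $v$. Ask $u$ to take its inward option and $v$ its outward option. This gives equality in (1).

It remains to check that these requests agree. Between two consecutive radial traversals, $W$ consists of one vertex node or of a sequence of face and auxiliary nodes. All these occurrences lie in one piece and have the same two options in the lift. The two radial edges lead to values $\alpha,\alpha'$, both among these options.

The first edge requests $\alpha$ if its chord points out of the piece, and the other option if it points in. The second does the same with $\alpha'$. By the displayed property, the requests agree both when $\alpha=\alpha'$ and when $\alpha\ne\alpha'$.

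Give the requested option to all the intervening occurrences. This gives equality on the intervening edges as well. If $W$ has no radial edge, choose the same option throughout its closed lift. In either case $W$ is balanced. ∎

## 6. Weighted 2-SAT with few unbalanced faces

**Lemma 9.** *Let $H$ be a loopless multigraph of size $m$ embedded in a closed surface of Euler genus $\gamma$, with a constraint (1) on each edge. Suppose every connected subgraph has at most $q$ unbalanced disc faces. Then one can minimize a rational linear function $c\cdot z$ over the $\pm1$ solutions, with any prescribed coordinates, or detect infeasibility. The time is $m^{O(\gamma+q+1)}$ times a polynomial in the encoding length of $c$.*

*Proof.* Write the constraints as $Az\ge0$.

**Step 1: reduction to nonnegative slack costs.** This is the persistence argument of Nemhauser and Trotter [18]. Solve the linear relaxation with $-1\le z\le1$ and the prescribed values, and stop if it is infeasible. Let $z^*$ be an optimum and put $I=\{u:|z^*_u|=1\}$.

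An edge $\varepsilon$ from $u\in I$ to $v\notin I$ must have $\sigma_{\varepsilon,u}z^*_u=1$. Its constraint is strict at $z^*$, and it remains satisfied for every $z_v\in[-1,1]$.

Given a $\pm1$ solution $z$, let $z'$ agree with $z^*$ on $I$ and with $z$ elsewhere. Then $z'$ is a solution. Moreover, $z^*+\theta(z-z')$ is feasible for the relaxation for small $\theta>0$, so $c\cdot z'\le c\cdot z$.

We may therefore fix the variables in $I$ and treat the components of $H-I$ separately. The only tight constraints involving such a component are on its own edges. By linear programming duality, its cost vector is a nonnegative combination of the rows of these edges. In particular, isolated vertices have zero cost.

We may now assume that $H=(V,E)$ is connected and has an edge, that nothing is prescribed, and that $c=A^{\mathsf T}\lambda$ for a computed $\lambda\ge0$.

**Step 2: slack vectors.** Put
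$$\mathcal S=\{Az/2: z\in\mathbb Z^V\text{ has only odd entries}\}\cap\mathbb Z_{\ge0}^E .$$
If $s=Az/2$, then $c\cdot z=2\lambda\cdot s$. If $z$ has odd entries and $Az\ge0$, then
$$0\le A\,\mathrm{sgn}(z)\le Az.$$
It therefore suffices to minimize $\lambda\cdot s$ over $\mathcal S$ and then take the signs of a corresponding $z$. If $\mathcal S$ is nonempty, some optimum lies in $\{0,1\}^E$.

Fix a rooted spanning tree, and let $t$ be the value of $z$ at its root. The equations $Az=2s$ on tree edges give $z_v=\pm t+2p_v(s)$, where $p_v$ is a linear form with coefficients in $\{0,\pm1\}$. For integral $s$, all entries of $z$ are odd exactly when $t$ is odd.

Each non-tree edge gives an equation $\kappa_e t=h_e(s)$, where $\kappa_e\in\{0,\pm1\}$ and $h_e$ has integer coefficients of absolute value at most two. If all $\kappa_e$ vanish, then $s=0$ belongs to $\mathcal S$ and is optimal.

Otherwise use one equation to write $t=h(s)$, and substitute into the rest. We obtain a system $\mathcal E$ of at most $|E|-|V|$ homogeneous equations, with integer coefficients of absolute value at most four. Its real solution space is $\operatorname{im}A$, and
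$$\mathcal S=\{s\in\mathbb Z^E_{\ge0}: s\text{ satisfies }\mathcal E,\ h(s)\text{ is odd}\}.$$

**Step 3: most equations come from faces.** Let a balanced disc face have boundary edges $\varepsilon_j=u_ju_{j+1}$ and witnessing signs $\zeta_j$, with cyclic indices. Put
$$\mu_j=\sigma_{\varepsilon_j,u_j}\zeta_j=-\sigma_{\varepsilon_j,u_{j+1}}\zeta_{j+1}.$$
Then $\mu_j(Az)_{\varepsilon_j}=\zeta_jz_{u_j}-\zeta_{j+1}z_{u_{j+1}}$. Summing shows that $\sum_j\mu_js_{\varepsilon_j}=0$ on $\operatorname{im}A$.

Let $B$ have one such row for each balanced disc face. Every column of $B$ has $\ell_1$-norm at most two, since an edge has two sides.

A face that is not a disc has nonpositive Euler characteristic. By Euler's formula, there are at least $|E|-|V|+2-\gamma$ disc faces. All but at most $q$ of them give rows of $B$.

Take a linear dependence among these rows, and assign coefficient zero to all other faces. The coefficients of two distinct faces sharing an edge have equal absolute value. The adjacency graph of the faces is connected, so a dependence that vanishes at one face vanishes everywhere. The space of dependences thus has dimension at most one, and
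$$\operatorname{rank}B\ge|E|-|V|+1-\gamma-q.$$

By Gaussian elimination we can select at most $\gamma+q$ equations from $\mathcal E$, forming a matrix $R$, such that
$$\mathcal S=\{s\in\mathbb Z^E_{\ge0}: Bs=0,\ Rs=0,\ h(s)\text{ is odd}\}.$$

**Step 4: a shortest-path computation.** We use a reordering argument in the spirit of Eisenbrand and Weismantel [11]. Form a digraph whose states are triples $(\beta,\rho,\pi)$, where:

- $\beta$ is an integer vector indexed by the rows of $B$, with $\|\beta\|_1\le2$;
- $\rho$ is an integer vector indexed by the rows of $R$, with $\|\rho\|_\infty\le4|E|$;
- $\pi\in\mathbb Z/2\mathbb Z$.

There are $m^{O(\gamma+q+1)}$ states. For each $e\in E$, allow a transition of cost $\lambda_e$ that adds $(B\mathbf 1_e,R\mathbf 1_e,h(\mathbf 1_e))$, whenever the result is a state.

The transition counts of a walk from $(0,0,0)$ to $(0,0,1)$ form a vector in $\mathcal S$ of the same cost.

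Conversely, take $s\in\mathcal S\cap\{0,1\}^E$ and order its support greedily. If the current sum $\beta$ of columns of $B$ is zero, take any remaining edge. Otherwise choose a coordinate $i$ with $\beta_i\ne0$. Since $Bs=0$, some remaining column has the opposite sign at $i$. That column has norm at most two, and at least two units cancel, so adding it does not increase $\|\beta\|_1$. The bound on $\rho$ holds in any order. Hence $s$ is represented by such a walk.

A shortest path therefore gives an optimum of $\mathcal S$. If there is no path, $\mathcal S$ is empty. ∎

## 7. Proof of the theorem and consequences

*Proof of Theorem 1.* For every connection listed by Lemma 3, do the following.

1. Compute a minimizer $x$ by Lemma 6. Skip the connection if $x$ is infeasible.
2. Make $x$ clean.
3. For every choice of moves at the branching nodes, solve the Boolean problem of Section 5. Lemmas 8 and 9 apply.
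4. Convert each feasible rounding found into a solution by Lemma 2(a).

Return the lightest solution found, with the edges $e_i$ removed. If none is found, report infeasibility.

Every output is a valid solution. Suppose an optimal solution has weight $\mathrm{OPT}$. By Lemmas 2(b) and 3, some listed connection has an integral placement of value $2\,\mathrm{OPT}<M$. The minimizer $x$ for this connection is therefore feasible.

By Lemma 5, the cleaned minimizer has a rounding of value at most $2\,\mathrm{OPT}$, and this rounding is feasible. Step 3 finds one at least as good. Step 4 then gives a solution of weight at most $\mathrm{OPT}$.

There are $n^{O(k+\gamma)}$ connections and at most $k^q$ Boolean problems for each. Each problem takes time $n^{O(\gamma+q)}L^{O(1)}$. Since $\gamma,q=O(k+g)$, the total time is $n^{O(k+g)}L^{O(1)}$. ∎

**Corollary 10.** *Suppose a weighted graph is given with a set of $a$ vertices and an embedding of Euler genus $g$ of the graph obtained by deleting them. In time $n^{O(p+a+g)}L^{O(1)}$ one can find, if they exist:*

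1. *vertex-disjoint trees of minimum total weight connecting prescribed disjoint terminal sets of total size $p$;*
2. *a minimum-weight subdivision of a prescribed graph with $p$ vertices and edges in total.*

*Proof.* Take an inclusion-minimal optimal subgraph. Mark its terminals, its branch vertices, and those of the $a$ special vertices that it uses. The marked vertices divide it into $O(p+a)$ paths.

Guess the marked vertices and the first and last edge of each path. Paths with at most two edges are now known. Delete the marked vertices, the special vertices, and the interior vertices of the known paths. Apply Theorem 1 to the middle parts of the remaining paths.

For the correct guess, this gives a subgraph of the required form and of no greater weight. Keep the best valid result over all guesses. ∎

Theorem 1 does not settle fixed-parameter tractability in $k$, the directed planar problem, or the problem in general graphs. The proof uses undirectedness in Lemma 4 and bounded genus in Lemmas 3, 7 and 9.
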